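\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amsfonts,amssymb,hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\CT}{CT}

\begin{document}
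\title{A Ball--Rivoal theorem beyond the square root\\ for $p$-adic zeta values of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The $p$-adic zeta value $\zeta_p(w)$ is the value at the cusp of the $p$-adic Eisenstein series of weight $1-w$.
We study the values $\zeta_p(E,w)$ of the same series at an elliptic curve $E$ over a number field with ordinary reduction.
We prove that $\zeta_p(E,3),\zeta_p(E,5),\ldots,\zeta_p(E,s)$ span a $\Q$-vector space of dimension at least $c\,(s/\log s)^{3/5}$, and at least $c\,(s/\log s)^{2/3}$ if $E$ has complex multiplication.
The second bound applies to non-critical values of Katz's $p$-adic $L$-functions.
Both exponents exceed the exponent $1/2$ in Fischler's theorem on odd zeta values.
The gain comes from pulling back one space of functions by many endomorphisms of $E$ in a single determinant.
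\end{abstract}

\section{Introduction}

The numbers $\zeta(3),\zeta(5),\zeta(7),\ldots$ are expected to be linearly independent over $\Q$, and so are their $p$-adic counterparts $\zeta_p(3),\zeta_p(5),\zeta_p(7),\ldots$\,.
Three theorems point in this direction. In each of them $s$ is an odd integer.

\begin{theorem}[Rivoal \cite{Riv}, 2000; Ball--Rivoal \cite{BR}, 2001]
As $s\to\infty$,
\[
\dim_\Q\Span_\Q\bigl(1,\zeta(3),\zeta(5),\ldots,\zeta(s)\bigr)\geqslant\frac{1-o(1)}{1+\log2}\cdot\log s.
\]
\end{theorem}

Sprang \cite{Spr} proved a logarithmic bound for $p$-adic zeta values in 2020, and Lai improved its constant.

\begin{theorem}[Lai \cite{Lai}, 2024]
For every prime $p$ and all sufficiently large $s$,
\[
\dim_\Q\Span_\Q\bigl(1,\zeta_p(3),\zeta_p(5),\ldots,\zeta_p(s)\bigr)\geqslant\frac{1.009}{1+\log2}\cdot\log s.
\]
\end{theorem}

A computer search in \cite{Lai} raises $1.009$ to $1.119$.
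For the classical values, Fischler reached a power of $s$.

\begin{theorem}[Fischler \cite{Fis26}, 2026]
For all sufficiently large $s$,
\[
\dim_\Q\Span_\Q\bigl(1,\zeta(3),\zeta(5),\ldots,\zeta(s)\bigr)\geqslant0.21\cdot\sqrt{\frac{s}{\log s}}.
\]
\end{theorem}

The exponent $1/2$ also appears in the lower bounds of \cite{LY,LS,FLSZ} for the number of irrational values.
All these results concern the multiplicative group.
In this paper we replace that group by an elliptic curve, and we obtain exponents larger than $1/2$.

Fix a prime $p$ and embeddings of $\overline{\Q}$ into $\C$ and $\C_p$. Let
\begin{equation}\label{eq_E}
E:\ y^2+a_1xy+a_3y=x^3+a_2x^2+a_4x+a_6,\qquad \omega=\frac{\dd x}{2y+a_1x+a_3},
\end{equation}
be an elliptic curve whose coefficients $a_i$ are algebraic integers.
We always assume that this equation has good or multiplicative reduction in $\C_p$; every elliptic curve over $\overline\Q$ has such an equation.
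We call $E$ \emph{ordinary} if the reduction is not supersingular.
Let $\Lambda\subset\C$ be the period lattice of $\omega$.
The Bernoulli--Hurwitz numbers (see \cite{Kat75}), in the normalization
\[
G_k=(k-1)!\sum_{\lambda\in\Lambda\setminus\{0\}}\lambda^{-k}\qquad(k\geqslant3),
\]
are algebraic. For ordinary $E$ and an integer $w\geqslant2$, the \emph{$p$-adic zeta value of $E$} is
\[
\zeta_p(E,w):=\lim_{j\to\infty}G_{1-w+j!}\ \in\C_p .
\]
The limit exists (see \S\ref{S_prel}), and it vanishes for even $w$.
If $\Lambda$ is replaced by $2\pi\sqrt{-1}\,\Z$, then $G_k$ becomes $\zeta(1-k)$ and the limit becomes $\zeta_p(w)$.
For odd $w$, the number $\zeta_p(E,w)$ is the value at $(E,\omega)$ of the $p$-adic Eisenstein series
\[
\zeta_p(w)+2\sum_{n\geqslant1}q^n\sum_{d\mid n,\ p\nmid d}d^{-w},
\]
which Calegari \cite{Cal} used to prove that $\zeta_2(3)$ and $\zeta_3(3)$ are irrational. Put
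\[
\gamma(E)=\begin{cases}2/3&\text{if $E$ has complex multiplication,}\\ 3/5&\text{otherwise.}\end{cases}
\]

\begin{theorem}\label{thm_main}
Let $E$ be ordinary. There is a constant $c>0$, depending only on $E$ and $p$, such that for every odd $s\geqslant5$ we have
\[
\dim_\Q\Span_\Q\bigl(1,\zeta_p(E,3),\zeta_p(E,5),\ldots,\zeta_p(E,s)\bigr)\geqslant c\cdot\Bigl(\frac{s}{\log s}\Bigr)^{\gamma(E)}.
\]
\end{theorem}

Next, let $F$ be an imaginary quadratic field in which $p$ splits.
Choose $\Omega\in\C^\times$ such that $\Omega\cO_F$ is the lattice of a curve \eqref{eq_E}; this curve is ordinary by Deuring's theorem.
Let $N_0$ be a positive integer prime to $p$, and let $\chi\colon\cO_F/N_0\cO_F\to\overline\Q$ be a non-zero function, for example a Dirichlet character.
For $k\leqslant-1$, define
\[
L_p(\chi,k):=\lim_{j\to\infty}\frac{(k+j!-1)!}{\Omega^{k+j!}}\sum_{\beta\in\cO_F\setminus\{0\}}\frac{\chi(\beta)}{\beta^{k+j!}}\ \in\C_p .
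\]
Suppose that $F$ has class number one and that $(\beta)\mapsto\chi(\beta)\beta^{-k}$ is a Hecke character.
Then, up to an algebraic factor and a power of the $p$-adic period, $L_p(\chi,k)$ is the value of Katz's $p$-adic $L$-function \cite{Kat76} at this non-critical character.

\begin{theorem}\label{thm_CM}
There is a constant $c>0$, independent of $s$, such that for every $s\geqslant4$ we have
\[
\dim_\Q\Span_\Q\bigl(1,L_p(\chi,-1),L_p(\chi,-2),\ldots,L_p(\chi,-s)\bigr)\geqslant c\cdot\Bigl(\frac{s}{\log s}\Bigr)^{2/3}.
\]
\end{theorem}

Both theorems are special cases of a result that also covers supersingular primes and arbitrary number fields.
A \emph{residue disc} is the set of points of $E(\C_p)$ that reduce to a given non-singular point.
A \emph{torsion cycle} is a non-zero finite formal sum $\fd=\sum_Pn_P[P]$, with $n_P\in\overline\Q$, of torsion points with non-singular reduction, such that the coefficients in each residue disc sum to zero.
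Let $z$ be the $p$-adic logarithm of $E$, so that $\dd z=\omega$ and $z$ vanishes at torsion points.
For $w\geqslant2$, the form $z^wx\,\omega$ has an analytic primitive on each residue disc.
Evaluating these primitives on $\fd$ gives a well-defined number
\[
\theta_w:=\int_{\fd}z^wx\,\omega\ \in\C_p .
\]

\begin{theorem}\label{thm_gen}
Let $\fd$ be a torsion cycle on $E$. There is a constant $c>0$, depending only on $E$, $p$ and $\fd$, such that for every $s\geqslant4$ and every number field $L$ we have
\[
\dim_L\Span_L\bigl(1,\theta_2,\theta_3,\ldots,\theta_s\bigr)\geqslant c\cdot\Bigl(\frac{s}{[L:\Q]\log s}\Bigr)^{\gamma(E)}.
\]
In particular, the degree of $\Q(\theta_2,\ldots,\theta_s)$ over $\Q$, finite or not, is at least $c^{1/\gamma(E)}\,s/\log s$.
\end{theorem}

Numbers of this kind arise as specializations of the $p$-adic elliptic polylogarithm \cite{BK,BKT}.
We know of no published lower bound for the dimension of their span.
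One expects this dimension to grow linearly in $s$, and we do not reach that order.
We prove nothing about any individual value, and we do not treat $\zeta(s)$ or $\zeta_p(s)$ themselves.

\subsection{Notation}

We fix a torsion cycle $\fd$, and a number field $K$ that contains the $n_P$ and over which the equation \eqref{eq_E}, the endomorphisms of $E$ and the points of $\fd$ are defined.
The letter $C$ denotes a positive constant that depends only on $E$, $p$, $\fd$ and $K$, and may change from line to line.
We write $D_k=\operatorname{lcm}(1,\ldots,k)$.
The \emph{house} of an algebraic number is the largest complex absolute value of its conjugates.

Let $\partial$ be the derivation with $\dd f=(\partial f)\,\omega$. It preserves $\cO_K[x,y]$. This ring has the $\cO_K$-basis
\[
e_{2j}=x^j,\qquad e_{2j+3}=x^jy\qquad(j\geqslant0).
\]
There is no $e_1$, and an index of $e_r$ is always understood to be different from $1$.
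In the parameter $t=-x/y$ at the origin $O$ we have (see \cite[Chapter IV]{Sil})
\begin{equation}\label{eq_exp}
e_r\in\pm t^{-r}\bigl(1+t\,\cO_K[[t]]\bigr),\qquad\omega\in\bigl(1+t\,\cO_K[[t]]\bigr)\dd t,\qquad z=\sum_{j\geqslant1}\frac{b_j}{j}\,t^j\quad(b_j\in\cO_K).
\end{equation}
We identify $\End(E)$ with a subring of $\cO_K$ through $\alpha^*\omega=\alpha\,\omega$, and we denote its rank by $\nu\in\{1,2\}$.

Over $\C$ we identify $E$ with $\C/\Lambda$ and call the complex variable $\xi$.
The Weierstrass function $\wp$ differs from $x$ by a constant.
We write $\F$ for the field of elliptic functions, and $\cE_m$ for the space of those that have no poles outside $\Lambda$ and a pole of order at most $m$ at $0$.

\subsection{An outline of the proof of Theorem \ref{thm_gen}}

The integral over $\fd$ of a polynomial in $x,y,z$ is a linear form in $1$ and the $\theta_w$.
Let $d$ be the dimension to be bounded, and let $n$ tend to infinity.
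We integrate products $(U\circ\alpha)\cdot V$.
Here $U$ runs over about $m=sn/2$ monomials $z^ix^j$, and $\alpha$ runs over a set $\cS$ of endomorphisms of degree at most $N$.
The function $V$ has a pole of order $O(k)$ at the origin and cancels the other poles of $U\circ\alpha$.
We prove three facts.
\begin{itemize}
\item The coefficients of the linear forms have height at most $s^{Ck}$.
\item If $k\geqslant(2d/|\cS|+4N+1)n$, then these linear forms yield a non-zero algebraic determinant of size at most $dm$.
\item In this determinant, $m$ rows can be replaced by rows of actual integrals. This contributes a factor $\exp(-m^2/C)$ to its $p$-adic norm.
\end{itemize}
For fixed $L$, Liouville's inequality then gives $s\ll d\,(N+d/|\cS|)\log s$.
The choice $\cS=\{1\}$ leads to $d\gg\sqrt{s/\log s}$.
But we may take $|\cS|\gg N^{\nu/2}$, and optimizing $N$ leads to the exponent $\gamma(E)$.

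\subsection{Similarities with the multiplicative case}

Two ideas come from Fischler \cite{Fis26}: denominators of size $s^{O(k)}$ can replace the usual $D_k^s$, and Shidlovsky's lemma can be applied to about $s$ related functions at once.
The pull-backs by $\alpha$ correspond to the sums over $b^{-1}\Z$ in the elimination method of Fischler--Sprang--Zudilin \cite{FSZ} and Lai--Yu \cite{LY}.
The factor that cancels the poles of $U\circ\alpha$ corresponds to the `middle factor' of \cite{LS,Lai}.
Our $p$-adic estimate is that of Laurent's interpolation determinants \cite{Lau}.
The recent Hankel determinants of Fauzan \cite{Fau} and of \cite{FLSZ} rely on a similar quadratic gain.

The main difference is that no hypergeometric series is available on $E$.
Partial fractions are replaced by reduction modulo exact forms, and the nonvanishing is proved with an elliptic Cauchy kernel.

\subsection{Structure of the paper}

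Section \ref{S_mult} contains a multiplicity estimate.
Section \ref{S_prel} expresses $\zeta_p(E,w)$ and $L_p(\chi,k)$ as integrals.
In Section \ref{S_setup} we construct the linear forms.
Their denominators and sizes are bounded in Sections \ref{S_arith} and \ref{S_arch}.
Section \ref{S_nonv} proves the nonvanishing property, and Section \ref{S_padic} gives the $p$-adic estimate.
The theorems are proved in Section \ref{S_proof}.

\section{A multiplicity estimate}\label{S_mult}

We need a form of Shidlovsky's lemma for several solutions.
More general results on the projective line can be found in \cite{BB,Fis18}.
The version we need on $E$ has a short proof.

Let $\cH=\C((\xi))[\log\xi]$. For $f\in\cH$, let $\ord f$ be the least exponent of $\xi$ that occurs in $f$.

\begin{lemma}\label{lem_mult}
Let $A$ be a $q\times q$ matrix over $\F$ such that the system $Y'=AY$ has a fundamental matrix $\Phi\in\mathrm{GL}_q(\cH)$.
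There is a constant $c_A$ with the following property.
Let $h\in\cE_m^q$ be a row vector, and let $Y_1,\ldots,Y_\sigma\in\cH^q$ be solutions such that $hY_1,\ldots,hY_\sigma$ are linearly independent over $\C$. Then
\[
\sum_{j=1}^\sigma\ord(hY_j)\leqslant qm+c_A .
\]
\end{lemma}

\begin{proof}
All implied constants depend only on $A$.
Complete $Y_1,\ldots,Y_\sigma$ to a basis $Y_1,\ldots,Y_q$ of solutions such that, for some $\rho\geqslant\sigma$, the functions $hY_1,\ldots,hY_\rho$ are linearly independent and $hY_j=0$ for $j>\rho$.
The matrix $\Phi_1$ with these columns is the product of $\Phi$ and a constant matrix.
Hence the entries of $\Phi_1$ and $\Phi_1^{-1}$ have order at least $-O(1)$.

Put $h_0=h$ and $h_{r+1}=h_r'+h_rA$, so that $h_rY_j=(hY_j)^{(r)}$.
Let $H$ be the matrix with rows $h_0,\ldots,h_{\rho-1}$.
Then $H=(W\mid0)\,\Phi_1^{-1}$, where $W$ is the Wronskian matrix of $hY_1,\ldots,hY_\rho$.
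Since $\det W\ne0$, the matrix $H$ has a non-zero $\rho\times\rho$ minor $g\in\F$, and
\[
\ord g\geqslant\ord\det W-O(1)\geqslant\sum_{j=1}^\sigma\ord(hY_j)-(\rho-\sigma)m-O(1).
\]
The poles of $g$ on $E\setminus\{O\}$ are among those of $A$ and have order $O(1)$.
Since $g$ has as many zeros as poles, we get $\ord g\leqslant O(1)$.
\end{proof}

\section{Preliminaries for $p$-adic zeta values of elliptic curves}\label{S_prel}

In this section $E$ is ordinary.
Let $N_0$ be prime to $p$, and let $f\colon E[N_0]\to\overline\Q$ be a non-zero function supported on points with non-singular reduction. Put
\[
G_k(f)=(k-1)!\sum_{\lambda\in N_0^{-1}\Lambda\setminus\{0\}}f(\lambda)\lambda^{-k}\qquad(k\geqslant3).
\]
Differentiating the series for $\wp$ gives the formal expansion
\begin{equation}\label{eq_gen}
\sum_Tf(T)\,x(T+z)=\frac{f(O)}{z^2}+\text{constant}+\sum_{k\geqslant3}(-1)^kG_k(f)\frac{z^{k-2}}{(k-2)!},
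\end{equation}
whose coefficients are algebraic.
Let $\Gamma$ be the $p$-torsion subgroup of the formal group of $E$. It has order $p$, and
\[
\fd_f=\sum_Tf(T)\sum_{P\in\Gamma}\bigl([T+P]-[T]\bigr)
\]
is a torsion cycle.
The following formula comes from the method of Katz \cite{Kat77}.

\begin{lemma}\label{lem_int}
For every $w\geqslant2$ we have, in $\C_p$,
\[
\lim_{j\to\infty}G_{1-w+j!}(f)=\frac1{p\cdot w!}\int_{\fd_f}z^wx\,\omega .
\]
\end{lemma}

\begin{proof}
Note that $u^{j!}\to1$ for every unit $u$ of $\C_p$.
Write $X=\log(1+S)$.
Consider a series $g\in\C_p((S))$ with bounded coefficients whose expansion in $X$ has the form
\[
g=\frac{c(g)}{X^2}+\sum_{k\geqslant2}m_k(g)\frac{X^{k-2}}{(k-2)!},
\]
and put $I(g)=\sum_{\varepsilon^p=1}\int_{S=0}^{\varepsilon-1}X^wg\,\dd X$. We claim that
\begin{equation}\label{eq_claim}
I(g)=(-1)^{w-1}p\cdot w!\lim_{j\to\infty}m_{1-w+j!}(g).
\end{equation}

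Suppose first that $c(g)=0$.
Then $g=\int_{\Z_p}(1+S)^v\,\dd\mu(v)$ for a bounded measure $\mu$, and $m_k(g)=\int v^{k-2}\,\dd\mu$.
So the limit exists and equals $\int_{\Z_p^\times}v^{-w-1}\,\dd\mu$.
Both sides of \eqref{eq_claim} are limits of their values at the truncations of $g$.
It is therefore enough to treat $g=(1+S)^v$ with $v\in\Z_{\geqslant0}$.
Both sides vanish for $v=0$.
For $v>0$, we integrate by parts and use that $X$ vanishes at both endpoints:
\[
\int_0^{\varepsilon-1}X^w(1+S)^v\,\dd X=(-1)^ww!\,\frac{\varepsilon^v-1}{v^{w+1}}.
\]
Summing over $\varepsilon$ gives \eqref{eq_claim}.

Next take $h=(1+S)/S^2=X^{-2}-\frac1{12}+\cdots$ and $b=1+p$.
The series $g=h(S)-b^2h((1+S)^b-1)$ has bounded coefficients and satisfies
\[
c(g)=0,\qquad m_k(g)=(1-b^k)\,m_k(h),\qquad I(g)=(1-b^{1-w})\,I(h).
\]
Hence \eqref{eq_claim} holds for $h$, and by linearity it holds in general.

The formal group of $E$ has height one.
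So there is an isomorphism $t=\iota(S)$ from the formal multiplicative group onto it, defined over the integers of $\C_p$ (see \cite{Lub,Kat77}).
We have $z=\Omega_pX$ for a unit $\Omega_p$, and $\Gamma$ corresponds to the points $S=\varepsilon-1$.
The series $g=\sum_Tf(T)\,x(T+\iota(S))$ has bounded coefficients, because a point $T\ne O$ of order prime to $p$ does not reduce to $O$.
By \eqref{eq_gen} it has the required form, with $m_k(g)=(-1)^k\Omega_p^{k-2}G_k(f)$ for $k\geqslant3$.
Also $I(g)=\Omega_p^{-w-1}\int_{\fd_f}z^wx\,\omega$.
The lemma now follows from \eqref{eq_claim}.
\end{proof}

\section{Setup for the proof}\label{S_setup}

We return to the setting of Theorem \ref{thm_gen}.

\subsection{The integral}

Let $\cA=K[x,y][z]$, where $z$ is regarded as an indeterminate with $\partial z=1$.
In each of the $\tau$ residue discs that meet the support of $\fd$, choose a base point $T$.
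We take $T=O$ in the disc of the origin, and a point of the support in every other disc.
On the disc of $T$ we use the parameter $t_T(Q)=t(Q-T)$, in which $z$ is given by the series \eqref{eq_exp}.

For $F\in\cA$, expand $F\omega=\sum_jF_{T,j}\,t_T^{\,j}\,\dd t_T/t_T$ and put
\begin{equation}\label{eq_L}
\cL(F)=\sum_T\cL^T(F),\qquad\cL^T(F)=\sum_{P\ne T}n_P\sum_{j\ne0}\frac{F_{T,j}}{j}\,t_T(P)^j,
\end{equation}
where $P$ runs over the disc of $T$.
Then $\cL(z^wx)=\theta_w$ for $w\geqslant2$.
We define $\theta_0$ and $\theta_1$ by the same formula.
Since $\fd$ has degree zero in each disc, we have
\begin{equation}\label{eq_B}
\cL(\partial G)=\cB(G):=\sum_{P\ne O}n_P\,G(P)+n_O\CT(G)\qquad(G\in\cA).
\end{equation}
Here $G(P)$ is computed with $z=0$, and $\CT(G)$ is the constant term of the expansion of $G$ in $t$ at $O$.
Thus $\cB$ takes values in $K$, and it vanishes on $K[z]$.

By \eqref{eq_exp}, for $r\geqslant2$ we have
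\begin{equation}\label{eq_tri}
\partial e_r=\pm r\,e_{r+1}+(\text{an $\cO_K$-linear combination of the $e_j$ with $j\leqslant r$}).
\end{equation}
It follows that every $F\in\cA$ of degree at most $s$ in $z$ can be written as
\begin{equation}\label{eq_red}
F=\partial G+\sum_{w=0}^s\rho_w(F)\,z^wx\qquad(G\in\cA,\ \rho_w(F)\in K).
\end{equation}
We normalize $G$ so that its coefficient of $1$, in the basis $z^we_r$, is zero.
The decomposition is then unique: by \eqref{eq_tri}, the relation $\partial G\in xK[z]$ forces $G\in K[z]$, and hence $\partial G=0$.
We put $\rho_*(F)=\cB(G)$.

\subsection{Parameters}

Fix $s\geqslant4$ and a number field $L\supset K$, and put
\[
d=\dim_L\Span_L(1,\theta_0,\theta_1,\ldots,\theta_s),\qquad a=\lfloor s/2\rfloor,\qquad N=\bigl\lceil d^{2/(\nu+2)}\bigr\rceil .
\]

Let $M_0$ be a positive integer that annihilates the support of $\fd$.
Choose a point $P_0\ne O$ in the support, and a lift $\sigma_0\in\C$ of $P_0$.
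The group of all $\beta\in\End(E)\otimes\Q$ with $\beta\sigma_0\in M_0^{-1}\Lambda$ is finitely generated.
So we can fix a positive multiple $M$ of $3M_0$, depending only on $E$ and $\fd$, such that
\begin{equation}\label{eq_M}
\beta\in\End(E)\otimes\Q\ \text{ and }\ \beta\sigma_0\in M_0^{-1}\Lambda\quad\Longrightarrow\quad M\beta\in\End(E).
\end{equation}
Define
\[
\cS=\{\alpha\in1+M\End(E):\deg\alpha\leqslant N\},\qquad\kappa=\bigl\lceil2d/|\cS|\bigr\rceil+4N+1 .
\]
Every $\alpha\in\cS$ fixes all the base points $T$.
Since $\deg\alpha=|\alpha|^2$ and $1\in\cS$, counting lattice points gives $|\cS|\geqslant N^{\nu/2}/C$. Therefore
\begin{equation}\label{eq_kappa}
\kappa\leqslant C\,d^{2/(\nu+2)}.
\end{equation}
Finally, $n$ is an integer that is sufficiently large in terms of all the preceding data, and
\[
m=a(n+1),\qquad k=\kappa n .
\]

\subsection{Rational functions}

For $\alpha\in\cS$, write
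\[
x\circ\alpha=\frac{\phi_\alpha(x)}{\psi_\alpha(x)}
\]
with $\phi_\alpha,\psi_\alpha\in\cO_K[x]$ having no common root. Their degrees are $\deg\alpha$ and $\deg\alpha-1$.
The scaling of these polynomials is fixed in Lemma \ref{lem_phi}.
Consider the $m$ monomials
\[
U_{i,j}=z^ix^j\qquad(0\leqslant i<a,\ 0\leqslant j\leqslant n).
\]
For $U$ in their span, put $\alpha^\sharp U=\psi_\alpha(x)^n\cdot(U\circ\alpha)$. Since $z\circ\alpha=\alpha z$, we have
\begin{equation}\label{eq_sharp}
\alpha^\sharp U_{i,j}=\alpha^iz^i\,\phi_\alpha(x)^j\,\psi_\alpha(x)^{n-j}\in\cA .
\end{equation}

\subsection{Linear forms}

For a vector $\bu=(u_*,u_0,\ldots,u_s)$ and $F$ as in \eqref{eq_red}, define
\[
\cL_\bu(F)=u_*\rho_*(F)+\sum_{w=0}^su_w\,\rho_w(F).
\]
Then $\cL_\bu(\partial G)=u_*\cB(G)$.
By \eqref{eq_B} and \eqref{eq_red} we have $\cL=\cL_{\boldsymbol\theta}$, where $\boldsymbol\theta=(1,\theta_0,\ldots,\theta_s)$.
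Choose a basis $1,\vartheta_2,\ldots,\vartheta_d$ of $\Span_L(1,\theta_0,\ldots,\theta_s)$, and write
\begin{equation}\label{eq_theta}
\boldsymbol\theta=\bu_1+\vartheta_2\bu_2+\cdots+\vartheta_d\bu_d,\qquad\bu_l\in L^{s+2}.
\end{equation}
The first coordinate of $\bu_1$ is $1$, and that of $\bu_l$ is $0$ for $l\geqslant2$.
These vectors do not depend on $n$.

We collect our linear forms into row vectors
\[
R_\bu(U)=\Bigl(\cL_\bu\bigl(\alpha^\sharp U\cdot z^be_r\bigr)\Bigr)_{\alpha\in\cS,\ 0\leqslant b\leqslant a,\ 0\leqslant r\leqslant k}.
\]
Each integrand is a combination of monomials $z^we_j$ with $w\leqslant2a-1\leqslant s$ and $j\leqslant2Nn+k\leqslant2k$.

\section{Arithmetic properties}\label{S_arith}

For $h\geqslant2$, put
\[
\Pi_h=(s+1)!\cdot\gcd\bigl(h!,\,D_h^{s+1}\bigr).
\]

\begin{lemma}\label{lem_Pi}
If $h$ is sufficiently large in terms of $s$, then $\Pi_h\leqslant s^{2h}$.
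\end{lemma}

\begin{proof}
Use $D_h^{s+1}$ for the primes $\ell\leqslant h/s$, and $h!$ for the others. By the prime number theorem,
\[
\log\gcd\bigl(h!,D_h^{s+1}\bigr)\leqslant\sum_{\ell\leqslant h/s}(s+1)\log h+\sum_{h/s<\ell\leqslant h}\frac{h\log\ell}{\ell-1}=\Bigl(\frac{s+1}s+\log s+o(1)\Bigr)h .
\]
It remains to note that $(s+1)/s<\log s$ for $s\geqslant4$.
\end{proof}

Let $A_0\in\Z_{>0}$ be a common denominator of the coefficients $n_P$ and of the coordinates of the points $P\ne O$ of $\fd$.

\begin{lemma}\label{lem_den}
Let $F=z^we_r$ with $w\leqslant s$ and $r\leqslant h$. Then $A_0^h\,\Pi_h^2\cdot\rho_j(F)\in\cO_K$ for $j=*,0,1,\ldots,s$.
\end{lemma}

\begin{proof}
We compute the decomposition \eqref{eq_red} in two ways.

First we lower the order of the pole.
By \eqref{eq_tri}, for $g\in\cO_K[z]$ and $j\geqslant2$ we have
\begin{equation}\label{eq_step}
g\,e_{j+1}\mp\frac1j\,\partial(g\,e_j)\in\frac1j\sum_{i\leqslant j}\cO_K[z]\,e_i .
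\end{equation}
Apply this for $j=r-1,\ldots,2$, and then integrate the remaining polynomial in $z$.
We find that $G$ is a combination of monomials $z^ie_j$ with $i\leqslant s+1$ and $j\leqslant h$.
Moreover, $(s+1)!\,h!$ is a common denominator of its coefficients and of $\rho_0(F),\ldots,\rho_s(F)$.

Second, we lower the degree in $z$.
Let $f$ be an $\cO_K$-combination of the $e_j$ with $j\leqslant h$.
Write $f=\partial g+cx+c'$, where $g$ is a $K$-combination of the $e_j$ with $2\leqslant j<h$.
We compare polar parts, as in \cite{Ked}.
The form $f\omega$ has integral coefficients in $t$, and $(cx+c')\omega$ has a pole of order at most $2$.
So the coefficient of $t^{-j}$ in $g$ lies in $j^{-1}\cO_K$ for $2\leqslant j<h$.
By \eqref{eq_exp} we get $D_hg\in\cO_K[x,y]$, and then $D_hc,\,D_hc'\in\cO_K$. Now use the identity
\[
z^if=\partial(z^ig)-i\,z^{i-1}g+z^i(cx+c')
\]
at most $s+1$ times, and integrate the remaining polynomial in $z$.
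This shows that $(s+1)!\,D_h^{s+1}$ is also a common denominator.
By uniqueness of the decomposition, so is $\Pi_h$.

It remains to apply $\cB$ to $z^ie_j$ for $i\leqslant s+1$ and $j\leqslant h$.
By \eqref{eq_exp}, the coefficients of $t^0,\ldots,t^h$ in $z^i$ have the denominator $D_h^{s+1}$.
They also have the denominator $h!$, because the series $\sum c_jt^j/j!$ with $c_j\in\cO_K$ form a ring.
Hence $\Pi_h\CT(z^ie_j)\in\cO_K$, and $A_0^h\,\Pi_h\,\cB(z^ie_j)\in\cO_K$.
\end{proof}

\section{Archimedean estimates}\label{S_arch}

\begin{lemma}\label{lem_size}
Let $h\geqslant s$, and let $F=z^we_r$ with $w\leqslant s$ and $r\leqslant h$. Then $\rho_j(F)$ has house at most $s^{Ch}$ for $j=*,0,1,\ldots,s$.
\end{lemma}

\begin{proof}
Fix an embedding of $K$ into $\C$, and use the $\ell^1$-norm for the basis $z^ie_j$.
By the Leibniz rule, $\partial e_j$ has norm at most $Cj$.
So each of the at most $h$ steps \eqref{eq_step} multiplies the norm by at most $C+s$.
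This bounds $\rho_0(F),\ldots,\rho_s(F)$ and the norm of $G$ by $s^{Ch}$.
The series for $z$, $t^2x$ and $t^3y$ converge near $t=0$.
Cauchy's inequality therefore gives $|\cB(z^ie_j)|\leqslant C^h$ for $i\leqslant s+1$ and $j\leqslant h$, which bounds $\rho_*(F)$.
\end{proof}

\begin{lemma}\label{lem_phi}
We can scale $\phi_\alpha,\psi_\alpha\in\cO_K[x]$ so that all their coefficients have house at most $C^{\deg\alpha}$.
\end{lemma}

\begin{proof}
Write $x\circ\alpha=\alpha^{-2}\phi(x)/\psi(x)$ with coprime monic $\phi,\psi\in K[x]$.
Fix a point $P_1$ with $x(P_1)=0$.
Every root of $\phi\psi$ has the form $x(Q)$ with $\alpha Q\in\{O,\pm P_1\}$.
The canonical height satisfies $\hat h(\alpha Q)=\deg\alpha\cdot\hat h(Q)$, so $\hat h(Q)\leqslant\hat h(P_1)$.
By \cite[Theorem VIII.9.3]{Sil}, the roots have absolute logarithmic height at most $C$.
By \cite[Theorem VIII.5.9]{Sil}, the coefficient vectors of $\phi$ and $\psi$ have logarithmic height at most $C\deg\alpha$.
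Since these coefficients lie in $K$, they have house at most $C^{\deg\alpha}$ and a common denominator $D\leqslant C^{\deg\alpha}$.
Take $\phi_\alpha=D\phi$ and $\psi_\alpha=D\alpha^2\psi$.
\end{proof}

\begin{proposition}\label{prop_height}
For all sufficiently large $n$, there is a positive integer $\delta_n$ such that the entries of all the rows $\delta_nR_{\bu_l}(U_{i,j})$ lie in $\cO_L$ and have house at most $s^{Ck}$.
\end{proposition}

\begin{proof}
By \eqref{eq_sharp} and Lemma \ref{lem_phi}, each $\alpha^\sharp U_{i,j}\cdot z^be_r$ is an $\cO_K$-combination of basis monomials, with coefficients of house at most $N^sC^{Nn}$.
Recall that $Nn\leqslant k$.
Let $\delta_n$ be $A_0^{2k}\,\Pi_{2k}^2$ times a fixed common denominator of the vectors $\bu_l$.
Now apply Lemmas \ref{lem_Pi}, \ref{lem_den} and \ref{lem_size} with $h=2k$.
The factors that do not depend on $n$ are at most $2^k$ when $n$ is large.
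\end{proof}

\section{The nonvanishing property}\label{S_nonv}

\begin{proposition}\label{prop_nonv}
Let $n$ be sufficiently large, and let $U_1,\ldots,U_d$ be $\C$-linear combinations of the $U_{i,j}$. If
\begin{equation}\label{eq_rel}
R_{\bu_1}(U_1)+R_{\bu_2}(U_2)+\cdots+R_{\bu_d}(U_d)=0,
\end{equation}
then $U_1=0$.
\end{proposition}

In this section we extend $\cL_{\bu_l}$ and $\cB$ by $\C$-linearity, and we apply them coefficientwise to Laurent series in $\xi$.

\subsection{The Cauchy kernel}

Let $\zeta_\Lambda$ be the Weierstrass zeta function, and put
\[
\cK(Q,\xi)=\zeta_\Lambda(Q-\xi)-\zeta_\Lambda(Q)+\zeta_\Lambda(\xi)=\frac12\cdot\frac{\wp'(Q)+\wp'(\xi)}{\wp(Q)-\wp(\xi)} .
\]
We regard $\cK$ as a Laurent series in $\xi$ with coefficients in $\C[x,y]$, where $x,y$ are the coordinates of $Q$. It has the following properties.
\begin{itemize}
\item[(K1)] The coefficient of $\xi^j$ is a combination of the $e_r$ with $r\leqslant j+1$.
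\item[(K2)] $(\partial+\dd/\dd\xi)\,\cK=\wp(Q)-\wp(\xi)$.
\item[(K3)] If $h\in\cE_j$, then $(h(Q)-h(\xi))\,\cK\in\C[x,y]\otimes\cE_{j+1}$.
\item[(K4)] If $i\geqslant0$ and $b\geqslant1$, then $\CT\bigl(z^i(z-\xi)^b\cK\bigr)=-\CT\bigl(z^{i-1}(z-\xi)^b\bigr)$.
\end{itemize}
The first two follow from $\zeta_\Lambda'=-\wp$.
For (K3), the function is regular on $(E\setminus\{O\})^2$, and for fixed $Q$ it has a pole of order at most $j+1$ at $\xi=0$.
For (K4), expand at $Q=O$ in the variable $z$.
Since $\zeta_\Lambda(v)-1/v$ is an odd power series, we have
\[
\cK+\frac1z\in\frac{z}{\xi(z-\xi)}+z\,\C[[z,\xi]] .
\]
After multiplication by $(z-\xi)^b$, every coefficient on the right lies in $z\,\C[[z]]$, so it has no constant term in $t$.

We shall use vectors indexed by $b=1,\ldots,a$. For $0\leqslant\beta\leqslant a$, put
\[
Z_\beta(\xi)=\Bigl(\tbinom b\beta(-\xi)^{b-\beta}\Bigr)_{b},
\]
and let $\cZ$ be the $\C$-span of these vectors.
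We have $Z_\beta'=-(\beta+1)Z_{\beta+1}$, with $Z_{a+1}=0$.
For every linear form $\ell$ on polynomials in $z$ of degree at most $a$, the vector $\bigl(\ell((z-\xi)^b)\bigr)_b$ belongs to $\cZ$.
For $1\leqslant l\leqslant d$ and $0\leqslant i<a$, define
\[
Y_{l,i}(\xi)=\Bigl(\cL_{\bu_l}\bigl(z^i(z-\xi)^b\cK\bigr)\Bigr)_{b}\in\C((\xi))^a .
\]

\begin{lemma}\label{lem_Y}
Put $\eta(\xi)=\sum_{P\ne O}n_P\,\cK(P,\xi)\in\F$. Then
\begin{equation}\label{eq_ode}
Y_{1,0}'+\eta Z_0\in\cZ,\qquad Y_{l,i}'-i\,Y_{l,i-1}\in\cZ\quad\text{for }(l,i)\ne(1,0).
\end{equation}
For $l\geqslant2$ the entries of $Y_{l,i}$ are polynomials.
The series $Y_{1,i}$ converge near $0$ and continue analytically along every path in $\C\setminus M_0^{-1}\Lambda$.
Near a point $\sigma\in\sigma_0+\Lambda$, every branch has the form
\begin{equation}\label{eq_log}
Y_{1,i}(\xi)=n_{P_0}Z_0(\sigma)\,(\xi-\sigma)^i\log(\xi-\sigma)+(\text{holomorphic}).
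\end{equation}
\end{lemma}

\begin{proof}
Let $G=z^i(z-\xi)^b\cK$. By (K2),
\[
\frac{\dd G}{\dd\xi}=i\,z^{i-1}(z-\xi)^b\cK+z^i(z-\xi)^b\wp(Q)-z^i(z-\xi)^b\wp(\xi)-\partial G .
\]
Apply $\cL_{\bu_l}$.
The first term gives $i\,Y_{l,i-1}$, and the second gives an element of $\cZ$.
The third gives zero, because $\cL_{\bu_l}$ vanishes on $\C[z]$.
The last gives zero if $l\geqslant2$, and $-\cB(G)$ if $l=1$.
In $\cB(G)$, the constant term contributes an element of $\cZ$ by (K4).
The points $P\ne O$ contribute $\eta Z_0$ if $i=0$, and nothing otherwise.
This proves \eqref{eq_ode}.

The function $\eta$ has only simple poles, all in $M_0^{-1}\Lambda$, and its residue at $\sigma$ is $-n_{P_0}$.
Also $\eta Z_0$ is holomorphic at $0$.
The remaining assertions follow from \eqref{eq_ode} by induction on $i$.
\end{proof}

\subsection{Functions of high order}

Assume \eqref{eq_rel}. Write $U_l=\sum_{i<a}z^iP_{l,i}(x)$ with $\deg P_{l,i}\leqslant n$. For $\alpha\in\cS$, put
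\[
V_\alpha(\xi)=\Bigl(\sum_{l=1}^d\cL_{\bu_l}\bigl(\alpha^\sharp U_l\cdot(z-\xi)^b\cK\bigr)\Bigr)_b,\qquad W_\alpha(\xi)=\frac{V_\alpha(\xi/\alpha)}{\psi_\alpha(x(\xi/\alpha))^n}.
\]
By (K1) and \eqref{eq_rel}, we have $V_\alpha=O(\xi^k)$.
The denominator of $W_\alpha$ has order at most $0$. So every component satisfies
\begin{equation}\label{eq_ord}
\ord W_{\alpha,b}\geqslant k .
\end{equation}
Now apply (K3) to $h=\psi_\alpha(x)^nP_{l,i}(x\circ\alpha)\in\cE_{2n\deg\alpha}$. We obtain
\begin{equation}\label{eq_W}
W_\alpha(\xi)=\sum_{l,i}P_{l,i}(x(\xi))\cdot\alpha^iY_{l,i}(\xi/\alpha)+\sum_{\beta=0}^ag_{\alpha,\beta}(\xi/\alpha)\,Z_\beta(\xi/\alpha),
\end{equation}
where $g_{\alpha,\beta}\in\psi_\alpha(x)^{-n}\cE_{2n\deg\alpha+1}$.
The divisor of $\psi_\alpha(x)$ is $2\sum_{P\in\ker\alpha}([P]-[O])$.
Hence $g_{\alpha,\beta}$ has poles only on $\ker\alpha$, each of order at most $2n+1$.
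Note that the coefficients $P_{l,i}(x(\xi))$ in \eqref{eq_W} are the same for all $\alpha$.

\begin{lemma}\label{lem_indep}
If $U_1\ne0$, then the $a|\cS|$ functions $W_{\alpha,b}$ are linearly independent over $\C$.
\end{lemma}

\begin{proof}
Suppose that $\sum c_{\alpha,b}W_{\alpha,b}=0$ is a non-trivial relation, and put $c_\alpha(\xi)=\sum_bc_{\alpha,b}(-\xi)^b$.
Among the $\alpha$ with $c_\alpha\ne0$, choose one of least degree.
Then choose a positive integer
\[
j\equiv1\pmod{M_0\textstyle\prod_{\alpha'\in\cS}\deg\alpha'}
\]
such that $\sigma=j\sigma_0$ satisfies $c_\alpha(\sigma)\ne0$. We have $\sigma\in\sigma_0+\Lambda$.

We claim that $\alpha\sigma/\alpha'\notin M_0^{-1}\Lambda$ for every $\alpha'\ne\alpha$ with $c_{\alpha'}\ne0$.
Otherwise $\alpha'$ divides $Mj\alpha$ in $\End(E)$, by \eqref{eq_M}.
Both $M$ and $j$ are invertible modulo $\alpha'$, so $\alpha=u\alpha'$ with $u\in\End(E)$.
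By minimality of $\deg\alpha$ we have $|u|=1$.
Since $u\equiv1\pmod M$ and $M\geqslant3$, we get $u=1$. This proves the claim.

Continue the relation analytically to a punctured neighbourhood of $\alpha\sigma$, along a path that avoids the discrete set $\bigcup_{\alpha'\in\cS}\alpha'M_0^{-1}\Lambda$.
By the claim and Lemma \ref{lem_Y}, the terms with $\alpha'\ne\alpha$ are meromorphic at $\alpha\sigma$.
By \eqref{eq_log} and \eqref{eq_W}, the relation becomes
\[
n_{P_0}\,c_\alpha(\sigma)\Bigl(\sum_{i<a}P_{1,i}(x(\xi))\,(\xi-\alpha\sigma)^i\Bigr)\log(\xi-\alpha\sigma)+(\text{meromorphic})=0 .
\]
So the sum in parentheses vanishes identically.
Since $\xi$ is transcendental over $\F$, all the $P_{1,i}$ are zero. This contradicts $U_1\ne0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop_nonv}}

We construct a differential system that does not depend on $n$.
For $\alpha\in\cS$, let $\F_\alpha$ be the field of elliptic functions for the lattice $\alpha\Lambda$, that is, the field of all $g(\xi/\alpha)$ with $g\in\F$.
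It is a Galois extension of $\F$ of degree $\deg\alpha$, whose group $\Lambda/\alpha\Lambda$ acts by translations.
Choose a basis of $\F_\alpha$ over $\F$ consisting of functions with no poles outside $\Lambda$, and let $(\gamma_{\alpha,\mu})_\mu$ be the dual basis for the trace form.
Taking traces shows that
\begin{equation}\label{eq_g}
g_{\alpha,\beta}(\xi/\alpha)=\sum_\mu h_{\alpha,\beta,\mu}(\xi)\,\gamma_{\alpha,\mu}(\xi),\qquad h_{\alpha,\beta,\mu}\in\cE_{2n+c_0},
\end{equation}
where $c_0\geqslant0$ does not depend on $n$.

Consider two families of vectors, each made of blocks of length $a$ indexed by $\cS$:
\begin{itemize}
\item $\mathbf Z_{\alpha,\beta,\mu}$, whose block $\alpha$ is $\gamma_{\alpha,\mu}(\xi)Z_\beta(\xi/\alpha)$ and whose other blocks are zero;
\item $\mathbf Y_{l,i}$, whose block $\alpha$ is $\alpha^iY_{l,i}(\xi/\alpha)$ for every $\alpha\in\cS$.
\end{itemize}
Their total number is
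\[
q=da+(a+1)\sum_{\alpha\in\cS}\deg\alpha\leqslant da+2aN|\cS| .
\]

For each $\alpha$, the functions $\gamma_{\alpha,\mu}$ satisfy a linear differential system over $\F$.
It has the meromorphic fundamental matrix $(\gamma_{\alpha,\mu}(\xi+\lambda))_{\mu,\,\lambda\in\Lambda/\alpha\Lambda}$.
The vectors $Z_\beta(\xi/\alpha)$ satisfy a system with a constant nilpotent matrix.
The vectors $\mathbf Z_{\alpha,\beta,\mu}$ satisfy the tensor product of these two systems.
Finally, by \eqref{eq_ode}, each $\mathbf Y_{l,i}'-i\,\mathbf Y_{l,i-1}$ is an $\F$-linear combination of the $\mathbf Z_{\alpha,\beta,\mu}$.

Together these relations form a block triangular system $Y'=AY$ of size $q$ over $\F$.
Its diagonal blocks have meromorphic fundamental matrices, and every element of $\cH$ has a primitive in $\cH$.
So the system has a fundamental matrix in $\mathrm{GL}_q(\cH)$.
For each pair $(\alpha,b)$, the $(\alpha,b)$-components of our $q$ vectors form a solution $Y^{(\alpha,b)}$.

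By \eqref{eq_W} and \eqref{eq_g}, there is a single row vector $h\in\cE_{2n+c_0}^q$ such that $W_{\alpha,b}=hY^{(\alpha,b)}$ for all $(\alpha,b)$.
Suppose that $U_1\ne0$. Then Lemma \ref{lem_indep}, Lemma \ref{lem_mult} and \eqref{eq_ord} give
\[
a|\cS|\,\kappa n\leqslant\bigl(da+2aN|\cS|\bigr)(2n+c_0)+c_A .
\]
Since $\kappa\geqslant2d/|\cS|+4N+1$, this fails for large $n$. \qed

\section{$p$-Adic estimates}\label{S_padic}

\begin{proposition}\label{prop_padic}
Let $n$ be sufficiently large.
Consider a square matrix over $\C_p$ whose first $m$ rows are the rows $R_{\boldsymbol\theta}(U_{i,j})$, restricted to some set of columns, and whose other entries have norm at most $1$.
Its determinant $\Delta$ satisfies
\[
|\Delta|_p\leqslant\exp\bigl(Ckm-m^2/C\bigr).
\]
\end{proposition}

\begin{proof}
Fix $\varrho\in(0,1)$, depending only on $\fd$, such that $|t_T(P)|_p\leqslant\varrho^3$ for all the pairs $T,P$ that occur in \eqref{eq_L}.
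For a Laurent series, write $\|\sum c_jt^j\|_\varrho=\sup_j|c_j|_p\varrho^j$.
Let $F$ be a Laurent series that converges on the punctured disc of $T$ and has a pole of order at most $2k$.
Since $|1/j|_p\leqslant|j|$, formula \eqref{eq_L} gives
\begin{equation}\label{eq_cont}
|\cL^T(F)|_p\leqslant C^k\,\|F\|_{\varrho^2}.
\end{equation}

Put $\epsilon_T=x$ if $T=O$, and $\epsilon_T=1$ otherwise.
For $0\leqslant j\leqslant n$, the function $x^j/\epsilon_T^n$ is a power series in $t_T$ with $p$-adically integral coefficients.
Also $\|z\|_\varrho\leqslant C$. So each $U=U_{i,j}$ has an expansion
\begin{equation}\label{eq_U}
U=\epsilon_T^n\sum_{v\geqslant0}c_{T,v}(U)\,t_T^{\,v},\qquad|c_{T,v}(U)|_p\leqslant C^s\varrho^{-v}.
\end{equation}

An element $\alpha\in\cS$ fixes $T$, and it acts on the disc of $T$ by a power series $[\alpha](t_T)$ with integral coefficients and no constant term.
Indeed, in the case of good reduction $\alpha$ extends to the smooth model, and in the case of multiplicative reduction $\alpha$ is an integer.
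Hence, on this disc,
\[
\alpha^\sharp U\cdot z^be_r=\sum_{v\geqslant0}c_{T,v}(U)\,[\alpha](t_T)^v\,J_{T,\alpha,b,r}.
\]
Here $J_{T,\alpha,b,r}$ equals $\phi_\alpha(x)^nz^be_r$ if $T=O$, and $\psi_\alpha(x)^nz^be_r$ otherwise.
This function does not depend on $U$ and has a pole of order at most $2k$.
Since $k\geqslant s$ for large $n$, its norm $\|\cdot\|_{\varrho^2}$ is at most $C^k$.
By \eqref{eq_cont}, we conclude that
\[
R_{\boldsymbol\theta}(U)=\sum_{T}\sum_{v\geqslant0}c_{T,v}(U)\,\mathbf A_{T,v},
\]
where the row $\mathbf A_{T,v}$ does not depend on $U$ and has entries of norm at most $C^k\varrho^{2v}$.

Expand $\Delta$ multilinearly in its first $m$ rows.
A term vanishes unless its $m$ pairs $(T,v)$ are distinct.
There are only $\tau$ base points, so in that case the sum of the $v$ is at least $\sum_{j<m}\lfloor j/\tau\rfloor\geqslant m^2/(2\tau)-2m$.
Together with \eqref{eq_U}, this gives $|\Delta|_p\leqslant C^{km}\varrho^{\,m^2/(2\tau)-2m}$.
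\end{proof}

\section{Proofs of the theorems}\label{S_proof}

\begin{proof}[Proof of Theorem \ref{thm_gen}]
Replacing $L$ by $LK$ does not increase the dimension, and it multiplies the degree by at most $[K:\Q]$.
So we may assume that $L\supset K$ and use the setup of Section \ref{S_setup}.

Among the rows $\delta_nR_{\bu_l}(U_{i,j})$ with $l\geqslant2$, choose a basis of their span.
Adjoin the $m$ rows $\delta_nR_{\bu_1}(U_{i,j})$.
By Proposition \ref{prop_nonv}, the resulting rows are linearly independent, and there are at most $dm$ of them.
Let $\Delta_n$ be a non-zero maximal minor of the matrix that they form.
By Proposition \ref{prop_height}, we have $\Delta_n\in\cO_L$, and for large $n$ its house is at most $s^{Ckdm}$. Therefore
\begin{equation}\label{eq_lower}
|\Delta_n|_p\geqslant|\mathrm N_{L/\Q}(\Delta_n)|_p\geqslant|\mathrm N_{L/\Q}(\Delta_n)|^{-1}\geqslant\exp\bigl(-C\,[L:\Q]\,kdm\log s\bigr).
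\end{equation}

By \eqref{eq_theta}, the difference $R_{\boldsymbol\theta}(U_{i,j})-R_{\bu_1}(U_{i,j})$ is a $\C_p$-linear combination of the chosen rows with $l\geqslant2$.
So $\Delta_n$ does not change when each row $\delta_nR_{\bu_1}(U_{i,j})$ is replaced by $\delta_nR_{\boldsymbol\theta}(U_{i,j})$.
Since $|\delta_n|_p\leqslant1$, Proposition \ref{prop_padic} gives $|\Delta_n|_p\leqslant\exp(Ckm-m^2/C)$.
Comparing with \eqref{eq_lower}, we find that
\[
m\leqslant C\,[L:\Q]\,kd\log s .
\]
Now $m\geqslant sn/3$ and $k=\kappa n$. By \eqref{eq_kappa},
\[
\frac{s}{[L:\Q]\log s}\leqslant C\,d\kappa\leqslant C\,d^{(\nu+4)/(\nu+2)}=C\,d^{1/\gamma(E)} .
\]
Finally, omitting $\theta_0$ and $\theta_1$ leaves a space of dimension at least $\max(d-2,1)\geqslant d/3$.
This proves the inequality of the theorem.
For the last assertion, take $L=\Q(\theta_2,\ldots,\theta_s)$ if this field has finite degree.
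\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Take $N_0=1$ and $f(O)=1$ in Lemma \ref{lem_int}.
For the cycle $\fd_f$ we get $\theta_w=p\cdot w!\,\zeta_p(E,w)$, which vanishes for even $w$.
Apply Theorem \ref{thm_gen} with $L=\Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_CM}]
Let $E$ be the curve with lattice $\Omega\cO_F$. It has good ordinary reduction, and $\gamma(E)=2/3$.
Define $f$ on $E[N_0]$ by $f(\Omega\beta/N_0)=\chi(\beta)$.
By Lemma \ref{lem_int}, the limit defining $L_p(\chi,1-w)$ exists for $w\geqslant2$, and for the cycle $\fd_f$ we have
\[
\theta_w=p\cdot w!\,N_0^{1-w}\,L_p(\chi,1-w).
\]
Apply Theorem \ref{thm_gen} with $L=\Q$.
\end{proof}

\end{document}
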